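# Exciton-exciton interaction in quantum wells. An asymptotically exact Hamiltonian and the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Hamiltonian of a dilute exciton gas from the Coulomb Hamiltonian of electrons and holes, with error bounds. It describes elementary bosons with direct and spin-exchange pair interactions fixed by two exact four-particle scattering lengths. For coupled wells with a sufficiently wide barrier, we prove that it gives the pressure of the degenerate gas in the thermodynamic limit, at zero and nonzero temperature. The relative error is a power of the density $n$, so the equivalence holds to all orders in $1/|\ln n|$. For finitely many excitons, the same Hamiltonian gives the low-lying levels and the time evolution in any structure that is stable against the formation of complexes. We obtain the low-density blue shift and a criterion for ferromagnetism.

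## I. INTRODUCTION

The blue shift of exciton luminescence, its spin splitting and the conversion of bright excitons into dark ones are usually calculated by treating excitons as interacting bosons. This is hard to justify, because colliding excitons exchange their constituents and deform each other.

Ben-Tabou de-Leon and Laikhtman [1] obtained a boson Hamiltonian by projecting the electron-hole Hamiltonian onto exciton states (see also [2]). They included excited states in second order and dropped three-exciton terms by power counting. In the mean-field approximation their Hamiltonian gives line shifts linear in the density and, as in [3], a ferromagnet at large well separation. A collision of two excitons, however, is not weak at any density.

The two-exciton problem has since been treated much more accurately [4,5], and biexcitons were found to unbind above a critical well separation [5,6]. Correlations strongly reduce the blue shift [5,7]. Monte Carlo results support a boson description of the bulk gas [8], and recent work has constructed variational potentials [9] and pseudopotentials [10]. Experiment has found two-component condensates where Hartree-Fock theory predicts a ferromagnet [11].

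The passage from two excitons to a gas has remained uncontrolled. Combescot and Betbeder-Matibet argued that no boson Hamiltonian with pair interaction can be correct, even at low density, because Pauli exclusion involves all the particles [12]. The rigorous results known to us give either an *ideal* gas of bound complexes [13], or interacting pairs within the BCS or Bogoliubov-Hartree-Fock approximation [14].

In this paper we prove that the dilute electron-hole gas in wide coupled wells has the thermodynamics of a four-component *interacting* Bose gas (Theorem 2). All excited and ionized states and all exchanges are included. The error is smaller than the interaction energy by a power of the density.

That only scattering lengths should matter is a familiar expectation [15]. Our contribution is its proof for this Coulomb system. We use a decomposition of the Coulomb kernel into scales [16], nearest-neighbor estimates [17], sliding localization [18] and the comparison of resolvents in different Hilbert spaces [19]. The additional ingredients are a bound that is polynomial in the number of excitons and a localization that does not break excitons apart.

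Section II defines the model. The exciton Hamiltonian is derived in Sec. III, and the thermodynamic limit is taken in Sec. IV. Section V treats the line shift and the polarization. Sections VI and VII contain the discussion and the conclusion. Two longer proofs are given in the appendices.

## II. THE ELECTRON-HOLE HAMILTONIAN

We use the model of [1], with $\hbar$, $k_B$, $e^2/\kappa$ and the reduced mass equal to one:

$$H=\mathcal T+\sum_{i<j}u_e(x_i-x_j)+\sum_{i<j}u_h(y_i-y_j)-\sum_{i,j}u(x_i-y_j).\tag{2.1}$$

Here $x_i,y_j\in\mathbb R^2$ are the positions of electrons and holes, and $\mathcal T$ is their kinetic energy. Both species are fermions with two spin states, which we label as spin 1/2. The exciton mass is $M=m_e+m_h$.

The potentials are averages of $[r^2+(z-z')^2]^{-1/2}$ over bounded densities confined to the wells. They are positive, at most $1/r$, at most logarithmically singular, and equal to $1/r+O(r^{-3})$ at large $r$.

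Let $\phi$ be the exciton ground state and $E_b$ its binding energy. The function $\phi$ is bounded and decays exponentially, and

$$H_1=-\tfrac12\Delta-u+E_b\ge c\,(1-|\phi\rangle\langle\phi|).$$

The positive constants $c,C$ never depend on particle numbers or on the small parameters below. We set

$$K=H+E_b\mathcal N/2,\qquad \mathcal N=N_e+N_h .$$

Let $r_{\min}$ be the smallest distance between like particles, and let $w=(1+r_{\min})^{-3/2}$. We call the structure *stable for $N$ excitons* if, for $N_e=N_h=N$,

$$K\ge\eta w^2\quad\text{with some }\eta>0.\tag{2.2}$$

This says that no complex of $N$ excitons is bound, even after a weak attraction is added.

For the thermodynamic limit we need extensive bounds. Denote the positions and charges of all particles by $z_a$ and $q_a$. Let $l_a$ be the distance from $z_a$ to the nearest like particle, and let

$$\Xi=\sum_{\text{like pairs}}(1+|z_a-z_b|)^{-3}.$$

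For an electron and a hole, $r$ is the relative coordinate, $R$ is the center of mass, and $D$ is the distance from $R$ to the nearest other particle. Given a large length $\rho$, let $\mathcal N_*$ count the particles that belong to no pair with $r\le\rho$ and $D\ge20\rho$.

**Lemma 1.** *Fix the masses and the well profiles, and let the barrier be sufficiently wide. There is a kernel $v$ with $u\le v\le\min(u_e,u_h)$ and the following properties. For every large $s$, $v=v_<+v_>$, where both parts are positive definite, $v_<$ vanishes for $r>s$, and*

$$|\nabla^jv_<|\le C(1+r)^{-1-j},\qquad|\nabla^jv_>|\le C(s+r)^{-1-j}\qquad(j\le2).$$

*Put $Q_>=\frac12\sum_{a,b}q_aq_bv_>(z_a-z_b)\ge0$ and $K_s=K-Q_>+C_0\mathcal N/s^3$, with a suitable constant $C_0$. For all particle numbers and every $\nu>0$,*

$$K_s\ge c\,\Xi,\qquad K_s\ge\mathcal T-C\mathcal N,\tag{2.3}$$

$$K_s\ge c_\nu\sum_a(1+l_a)^{-2-\nu},\tag{2.4}$$

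$$\mathcal N_*\le C\rho^3K_s+Ce^{-c\rho}\mathcal N.\tag{2.5}$$

*These bounds also hold for $K_\infty=K$. In particular, (2.2) holds with $\eta$ independent of $N$.*

The proof is in Appendix A.

Below, $\xi$ is a fixed smooth decreasing function, equal to 1 on $[0,1]$ and to 0 beyond 2. We often use the IMS localization formula: if $\sum j_k^2=1$, then $\sum\langle j_k\Psi,Kj_k\Psi\rangle$ exceeds $\langle\Psi,K\Psi\rangle$ by at most $C\sum\|\Psi\nabla j_k\|^2$. Merging pieces of a partition does not increase this error.

## III. DERIVATION OF THE EXCITON HAMILTONIAN

In this section the structure is arbitrary, provided (2.2) holds for $N$ excitons and for two. Constants may depend on $\eta$. For $N=1$ we put $w=0$.

### A. Exciton states

Take a large length $b$. Let $\phi_b$ be the normalized function $\xi(20r/b)\phi$, so that $\|H_1\phi_b\|\le Ce^{-cb}$, and let $\chi(R)=1-\xi(R/b)$. To a symmetric function $\Phi$ of $N$ positions and spins in $\mathbb C^2\otimes\mathbb C^2$ we assign the fermion state

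$$J\Phi=\mathcal A\Big[\Phi\prod_{i<j}\chi(R_{ij})\prod_i\phi_b(r_i)\Big].\tag{3.1}$$

Here $\mathcal A$ is $(N!)^{-1/2}$ times the signed sum over electron permutations. Antisymmetry in the holes follows from the symmetry of $\Phi$. The terms of the sum have disjoint supports, so $J^\dagger J=\prod\chi^2\le1$. The map conserves the total electron spin and the total hole spin.

**Lemma 2.** $\;1-JJ^\dagger\le C(K+N^2/b+b^3w^2)$.

*Proof.* We use partitions with one cosine or sine factor for each pair of particles. Their IMS errors are at most $CN^2/b^2$.

First split off from $\Psi$ an antisymmetric piece $\Psi'$ that vanishes for $r_{\min}<4b$ and equals $\Psi$ for $r_{\min}>8b$. The remaining piece has nonnegative energy, and $\|\Psi-\Psi'\|^2\le Cb^3\|w\Psi\|^2$.

Next split $\Psi'$ according to whether each electron-hole distance is below $b/5$ (a bond) or above $b/10$. No particle has two bonds. On a piece with $m$ bonds,

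$$K\ge\sum_{\rm bonds}H_1+(N-m)E_b-10N^2/b.$$

Up to $CN^2/b$, this is at least $c$ if $m<N$. If $m=N$, it is at least $c(1-P)$, where $P$ projects onto $\prod\phi_b$. Where both this product and $\Psi'$ are nonzero, the partition factor and all the $\chi$ equal one. The projected squared norms therefore sum to $\|J^\dagger\Psi'\|^2$.

Thus $\langle\Psi',(1-JJ^\dagger)\Psi'\rangle\le C\langle\Psi,(K+N^2/b)\Psi\rangle$. Since $0\le1-JJ^\dagger\le1$, the lemma follows. ∎

### B. Two-exciton problem

Let $K_4$ be $K$ for two excitons with the total center of mass removed. Its variables are the relative position $R$ of the excitons and their internal coordinates $r_1,r_2$:

$$K_4=-\Delta_R/M+H_1(r_1)+H_1(r_2)+W,$$

where $W$ is the Coulomb energy between the two pairs. Neutrality gives $|W|\le C(1+r_1)(1+r_2)R^{-3}$ for large $R$ and $r_1+r_2<R/4$. Since $\phi$ decays exponentially and $W$ is locally square integrable, for every $k$

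$$\|(1+r_1+r_2)^kW\phi\phi\|_{L^2(dr_1dr_2)}\le C_k(1+R)^{-3}.\tag{3.2}$$

In an $s$-wave collision, the electron spins and the hole spins form either two triplets ($\tau=1$) or two singlets ($\tau=-1$). If $X$ interchanges the electron coordinates, the orbital function satisfies $XF=-\tau F$ and is even under the interchange of excitons.

Write $Ig=(1-\tau X)[g(R)\phi\phi]$ and $\theta=1-\xi(R)$. Let $\varrho$ be the mass-weighted hyperradius, which is invariant under $X$. Let $L^2_\sigma$ be the space with norm $\|(1+\varrho)^\sigma\cdot\|$. For functions of $R$ alone, the weight is $(1+R)^\sigma$.

**Lemma 3.** *In each channel there are a length $a_\tau\in(0,\infty)$ and a solution of $K_4F_\tau=0$ of the form*

$$F_\tau=I[\theta\ln(R/a_\tau)+g_1]+F_1,\tag{3.3}$$

*with $g_1\in L^2_{-1/6}$, $\nabla g_1\in L^2_{5/6}$ and $F_1,\nabla F_1\in L^2_{3/2}$.*

The proof is in Appendix B. Equation (3.3) defines the exact triplet and singlet scattering lengths, $a_t$ and $a_s$.

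We need the part of $F_\tau$ that (3.1) misses:

$$F_\tau^{\rm in}=\xi(\varrho/C_1b)\big\{F_\tau-(1-\tau X)[\chi\ln(R/a_\tau)\phi_b\phi_b]\big\}.$$

Here $C_1$ is so large that the cutoff equals one whenever $R\le2b$ and $r_1,r_2\le b$. Then $\|F^{\rm in}_\tau\|\le Cb^{7/6}$, and

$$K_4F_\tau^{\rm in}=(1-\tau X)\big[M^{-1}\Delta\big(\chi\ln(R/a_\tau)\big)\phi_b\phi_b\big]+e_\tau,\qquad\|w^{-1}e_\tau\|\le Cb^{-1/3}.\tag{3.4}$$

To check the last bound, note that apart from exponentially small terms $e_\tau$ has two sources. The term containing $W$ contributes $Cb^{-1/2}\ln b$, by (3.2). The other source is the commutator of $K_4$ with the cutoff. It has the form

$$O(b^{-2})+O(b^{-2})\,(R\cdot\nabla_R+r_1\cdot\nabla_1+r_2\cdot\nabla_2)$$

and acts on $Ig_1+F_1$. Its contribution is at most $Cb^{3/2}(b^{-2+1/6}+b^{-1-3/2})$.

### C. Hamiltonian of $N$ excitons

Choose continuous, compactly supported, radial potentials $U_t,U_s\ge0$, positive at the origin, with scattering lengths $a_t,a_s$. This means that the regular solution of $(-\Delta/M+U_\tau)f_\tau=0$ equals $\ln(R/a_\tau)$ at large $R$. It is positive and increasing. Such potentials exist by scaling, and constants may depend on the choice.

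With $P^e_{ij}$ the interchange of electron spins, define

$$K_B=-\sum_i\frac{\Delta_i}{2M}+\sum_{i<j}\Big[\frac{U_t+U_s}2(R_{ij})+\frac{U_t-U_s}2(R_{ij})\,P^e_{ij}\Big].\tag{3.5}$$

This has the spin structure found in [1], with nonperturbative couplings.

We also allow a trap $V\ge0$, adding $\frac12\sum_aV(z_a)$ to $K$ and $\sum_iV(R_i)$ to $K_B$. For a small energy $E$, put

$$b=E^{-1/10},\qquad G=E(K+E)^{-1},\qquad G_B=E(K_B+E)^{-1}.$$

**Theorem 1.** *If $|\nabla V|\le E^{3/2}$, then*

$$\|G-JG_BJ^\dagger\|+\|(1-J^\dagger J)G_B\|\le\delta_N\equiv CN^CE^{1/40}.\tag{3.6}$$

*If $\delta_N$ is small, the $k$th min-max levels in any sector of fixed spin projections satisfy*

$$|\lambda_k-\lambda_k^B|\le C\delta_NE\tag{3.7}$$

*whenever one of them is at most $E$. For normalized $\Phi$ in the spectral subspace $K_B\le E$,*

$$\|e^{-itK}J\Phi-Je^{-itK_B}\Phi\|\le C\delta_N(1+E|t|).\tag{3.8}$$

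*Proof.* In this proof, $\lesssim$ hides fixed powers of $N$ and $\ln b$. Let $\Phi=G_B\Phi_0$ with $\|\Phi_0\|=1$, so that $\|K_B\Phi\|\le E$. We construct a fermion state $\hat\Phi$ with $\|\hat\Phi-J\Phi\|\lesssim b^{-1/3}$ and

$$K\hat\Phi-JK_B\Phi=\mathcal R_1+\mathcal R_2,\qquad\|\mathcal R_1\|\lesssim b^{-1/3}E,\qquad\|w^{-1}\mathcal R_2\|\lesssim b^{-1/3}E^{1/2}.\tag{3.9}$$

*Step 1: multiple collisions.* Put $B=b^3$. The potential in $K_B$ is a nonnegative matrix, so by the Trotter formula $e^{-tK_B}$ is dominated pointwise by the free heat kernel. That kernel maps $L^2$ to $L^\infty$ with norm $Ct^{-1/2}$ in two variables and $Ct^{-1}$ in four. Integrating against $Ee^{-tE}$ gives, for distinct pairs $ij$ and $kl$,

$$\sup_{R_{ij}}\|\Phi(R_{ij},\cdot)\|\lesssim E^{1/2},\qquad\|\Phi\|_{\{R_{ij},R_{kl}<4B\}}\lesssim B^2E.\tag{3.10}$$

The first bound implies $\|(1-J^\dagger J)G_B\|\lesssim bE^{1/2}$.

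Test $K_B\Phi$ against $\Phi$ times a squared cutoff on the second region. This gives $\|\nabla\Phi\|_{\{R_{ij},R_{kl}<2B\}}\lesssim BE$. Testing against $\Phi$ and against $\sum_iV(R_i)\Phi$ gives $\|\nabla\Phi\|\lesssim E^{1/2}$ and $\|\sum_iV(R_i)\Phi\|\lesssim E$.

Let $\Phi_1$ be $\Phi$ times the product of $1-\xi\big((R_{ij}^2+R_{kl}^2)^{1/2}/B\big)$ over all distinct pairs $ij,kl$. The preceding bounds give

$$\|\Phi_1-\Phi\|\lesssim B^2E,\qquad\|K_B(\Phi_1-\Phi)\|\lesssim E.$$

Both functions are supported where some distance is below $2B$. Hence

$$\|w^{-1}JK_B(\Phi_1-\Phi)\|\lesssim B^{3/2}E=b^{-1/2}E^{1/2}.\tag{3.11}$$

*Step 2: one collision.* Fix a pair, write $R=R_{ij}$, and let $Z$ denote its center of mass and the other positions. On the support of $\Phi_{ij}=\xi(4R/B)\Phi_1$, all other distances exceed $B/2$.

Let $k_2=-\Delta_R/M+U$ be the relative Hamiltonian of the pair. Step 1 gives

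$$\|(k_2+\mathcal T_Z)\Phi_{ij}\|\lesssim\zeta\equiv E^{1/2}/B.$$

The two operators commute and are nonnegative, so each satisfies this bound separately.

Let $f$ be the spin matrix equal to $f_\tau$ where $P^e=\tau$. Let $c(Z)$ be the average of $f^{-1}\Phi_{ij}$ over $R<1$. It is symmetric in the two exciton spins, and

$$\|c\|\lesssim E^{1/2},\qquad\|\mathcal T_Zc\|\lesssim\zeta.$$

We claim that

$$\|[\Delta_R,\chi](\Phi_{ij}-fc)\|\lesssim b\zeta.\tag{3.12}$$

Write the angular average of $\Phi_{ij}$ as $fg$. In each spin channel,

$$Rf^2g'=-M\int_0^Rf\,k_2(fg)\,R'dR'.$$

Since $f$ is positive and increasing, $\|g'(R,\cdot)\|\lesssim\zeta$. Therefore $\|g(R,\cdot)-c\|\lesssim(1+R)\zeta$, and this part contributes $\lesssim\zeta$ to (3.12).

The remaining part $\psi$ has zero angular average. Put $m=(1+R)^{-1/2}$. Then $\|m\psi/R\|\le\|\nabla_R(m\psi)\|$ and $|\nabla m|\le m/2R$, so

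$$\tfrac34\|\nabla_R(m\psi)\|^2\le M\,{\rm Re}\langle m^2\psi,k_2\psi\rangle\lesssim\|\nabla_R(m\psi)\|\,B^{1/2}\zeta.$$

This part contributes $\lesssim b^{-1/2}B^{1/2}\zeta=b\zeta$, which proves (3.12).

*Step 3: insertion of the four-particle solution.* Define

$$\hat\Phi=J\Phi_1+\frac12\sum_{i<j}\sum_\tau\mathcal A\Big[c_{ij,\tau}F^{\rm in}_\tau\prod_{k\ne i,j}\phi_b(r_k)\Big],$$

where $c_{ij,\tau}$ is the component of $c$ in channel $\tau$. In each added term, at most two permutations overlap at any point. Thus $\|\hat\Phi-J\Phi\|\lesssim B^2E+b^{7/6}E^{1/2}$.

On the support of $\Phi_1$, at most one $\chi$ differs from one. When $K$ acts on $J\Phi_1$, these cutoffs produce the terms $-M^{-1}[\Delta_R,\chi]\Phi_{ij}$. By (3.4), the added terms produce $+M^{-1}[\Delta_R,\chi]fc$.

Besides (3.11), the contributions to $\|w^{-1}\mathcal R_2\|$ are as follows.

| Source | Bound |
|---|---|
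| Mismatch (3.12) | $b^{5/2}\zeta=b^{-1/2}E^{1/2}$ |
| Coulomb tails $W$ in $J\Phi_1$, by (3.2) and (3.10) | $b^{-1/2}E^{1/2}$ |
| Error $e_\tau$ in (3.4) | $b^{-1/3}E^{1/2}$ |
| $\mathcal T_Z$, the trap, and the $O(N^2/B)$ interactions involving spectators, acting on $cF^{\rm in}$ | $b^{3/2+7/6}\zeta=b^{-1/3}E^{1/2}$ |

The terms with $H_1\phi_b$ are exponentially small, and the variation of $V$ inside an exciton gives $\lesssim E^{3/2}$. These form $\mathcal R_1$. This proves (3.9).

*Step 4: resolvents.* By (2.2), $\|(K+E)^{-1}w\|\le(\eta E)^{-1/2}$. Applying $(K+E)^{-1}$ to (3.9) therefore gives $\|GJ-JG_B\|\lesssim b^{-1/3}$. Lemma 2 gives

$$\|G(1-JJ^\dagger)\|^2\lesssim E+b^{-1}+b^3E.$$

Since $b^{-1/4}=E^{1/40}$, these bounds prove (3.6). The min-max principle gives (3.7). Finally, (3.8) follows from Duhamel's formula and the identity $G(KJ-JK_B)G_B=E(JG_B-GJ)$. ∎

## IV. THERMODYNAMIC LIMIT

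Let $\mu$ be the exciton chemical potential measured from $-E_b$, and let $h_e,h_h$ be Zeeman energies. In a square $\Lambda$ with hard walls, the pressure is

$$p_\Lambda=\frac T{|\Lambda|}\ln{\rm Tr}\,e^{-(K-\mathcal M)/T},\qquad\mathcal M=\mu\mathcal N/2+h_eS_e^z+h_hS_h^z.$$

The trace runs over all $N_e,N_h$, and $T=0$ is understood as a limit. Let $p_B$ be the infinite-volume pressure of the Bose gas (3.5), with $\mathcal N=2N$.

**Theorem 2.** *For the structures of Lemma 1, there is $\gamma>0$ such that, for all small $\varepsilon$,*

$$\limsup_{|\Lambda|\to\infty}|p_\Lambda-p_B|\le C\varepsilon^{2+\gamma}\tag{4.1}$$

*uniformly in $0\le T\le\varepsilon$ and $|\mu|,|h_e|,|h_h|\le\varepsilon$. The same holds if both systems are restricted to fully polarized states.*

Up to logarithms, a degenerate gas in this range has density of order $\varepsilon$ and pressure of order $\varepsilon^2$.

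The proof uses a feature of two dimensions: the healing length exceeds the interparticle distance only logarithmically. Cells containing a small power of $1/\varepsilon$ particles are therefore large enough for localization and small enough for Theorem 1.

Fix a sufficiently small $\alpha>0$ and put

$$L=\varepsilon^{-1/2-2\alpha},\qquad\ell=\varepsilon^{-1/2-\alpha},\qquad s=\varepsilon^{-(1+\alpha)/3},\qquad\rho=\ln^2\varepsilon,$$

$$N_1=\varepsilon^{-6\alpha},\qquad E=\varepsilon^{1-7\alpha},\qquad\delta=\varepsilon^{\alpha/2}.$$

In this section, $\lesssim$ hides only powers of $|\ln\varepsilon|$. Lemma 1 gives

$$K\ge K_s-C\varepsilon^{1+\alpha}\mathcal N,\qquad\mathcal N_*+\Xi\lesssim K_s+\varepsilon^2\mathcal N.\tag{4.2}$$

### A. Division into cells

Take a partition $\sum_{\sigma\in\mathbb Z^2}\omega_\sigma^2=1$ with $\omega_\sigma(z)=\omega(z-t-L\sigma)$. Each function is supported in a square of side $L+2\ell$ and varies on the scale $\ell$. Outside strips of area fraction $O(\ell/L)$, it takes only the values 0 and 1.

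Assigning particles to cells independently would ionize too many excitons. We therefore first *tie* each electron-hole pair with probability $\sin^2\vartheta$, where

$$\vartheta=\tfrac\pi2\,\xi(r/\rho)\,[1-\xi(D/10\rho)].$$

Pairs with $\vartheta\ne0$ are disjoint, and at most $\mathcal N_*$ particles remain untied. Each tied pair then receives a common label $\sigma$ with probability $\omega_\sigma^2(R)$. Each untied particle receives its label with probability $\omega_\sigma^2(z_a)$. These choices are independent.

Let $\Pi$ be the resulting probability of the labels at given positions. The map $\Psi\mapsto\sqrt\Pi\,\Psi$ preserves the norm and the antisymmetry. It is thus an isometry into the tensor product of the Fock spaces of the cells. We estimate its energy cost, averaged over the shift $t$.

The kinetic cost is at most $C\sum|\nabla\sqrt\Pi|^2$, which is additive over independent factors. A pair contributes at most $C(|\nabla\vartheta|^2+\ell^{-2})$. It contributes nothing unless it lies within $2\rho$ of a strip, and $\nabla\vartheta$ vanishes unless the pair is counted in $\mathcal N_*$. The average cost is therefore

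$$\lesssim\mathcal N/\ell^2+(\ell/L)\mathcal N_*.$$

The interaction in $K_s$ consists of $q_aq_bv_<$ and nonnegative pair potentials. Between different cells, the latter can be dropped. For $v_<$, consider two units (tied pairs or untied particles) at separation $R$. Their labels differ with average probability

$$1-L^{-2}\!\int\omega^2(z)\,\omega^2(z+R)\,dz=\pi_0+O(R^2/\ell^2),\qquad0\le\pi_0\le C\ell/L.$$

The linear term vanishes because the integral is even in $R$. Only $R\le2s$ matters, and there are three cases.

1. Two tied pairs interact by $O(\rho^2R^{-3})$. Their total contribution is $\lesssim(\ell/L)\Xi$ in absolute value.
2. A tied pair and an untied particle interact by $O(\rho R^{-2})$. Tied pairs are at least $8\rho$ apart, so the sum over them is logarithmic. The total is $\lesssim(\ell/L)\mathcal N_*$.
3. For untied particles, the term with $\pi_0$ is at least $-C\pi_0\mathcal N_*$, because $v_<$ is positive definite. The remainder is $O(s/\ell^2)$ per pair. If $n_j$ are the occupation numbers of unit squares by untied particles, the number of such pairs is at most $Cs^2\sum n_j^2\le Cs^2(\mathcal N_*+\Xi)$.

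Now $\ell/L=s^3/\ell^2=\varepsilon^\alpha$. By (4.2), for every state there is a shift for which

$$(1-\delta)\sum_\sigma\langle K_{s,\sigma}\rangle\le\langle K_s\rangle+\delta\varepsilon\langle\mathcal N\rangle,$$

where $K_{s,\sigma}$ acts in cell $\sigma$ with hard walls.

An isometry preserves entropy, and entropy is subadditive over cells. The Gibbs variational principle therefore gives

$$L^2\limsup p_\Lambda\le T\ln{\rm Tr}_{\rm cell}\exp\{-[(1-\delta)K_s-\mathcal M-2\delta\varepsilon\mathcal N]/T\}.\tag{4.3}$$

### B. Levels in one cell

Discs of radius $l_a/2$ around like particles are disjoint. For large $\mathcal N$, a fixed fraction of the particles therefore has $l_a\le CL/\sqrt{\mathcal N}$, and (2.4) gives

$$K_s\ge c_\nu\mathcal N(1+L/\sqrt{\mathcal N})^{-2-\nu}.\tag{4.4}$$

With $\nu=\alpha$, this exceeds $\varepsilon^{1-\alpha}\mathcal N$ when $\mathcal N>N_1$.

Call a level $\lambda$ of $K_s$ *high* if $\lambda>E/2$, and *low* otherwise. Every high level satisfies $\lambda\ge\varepsilon^{1-\alpha}\mathcal N/2$. By (2.3), ${\rm Tr}_{\mathcal N}\,e^{-K_s}\le(CL^2)^{\mathcal N}$. The high levels thus contribute at most

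$$\sum_{\mathcal N\ge1}\big(CL^2e^{-c\varepsilon^{-\alpha}}\big)^{\mathcal N}\le1$$

to the trace in (4.3). The vacuum contributes one, so omitting the high levels changes the pressure by at most $\varepsilon/L^2=\varepsilon^{2+4\alpha}$.

Low levels have $\mathcal N\le N_1$. They are neutral by (4.2), because a charged configuration has $\mathcal N_*\ge1$.

For $\mathcal N\le N_1$, separate in $Q_>$ the self-energies of isolated pairs, the terms involving a particle counted in $\mathcal N_*$, and the interactions between isolated pairs. Using (2.4) with $\nu=1/2$,

$$Q_>\lesssim\frac{\mathcal N}{s^3}+\frac{N_1\mathcal N_*}s+N_1\sum_a(s+l_a)^{-3}\lesssim\varepsilon^{1+\alpha}\mathcal N+N_1s^{-1/2}K_s.$$

Hence $K\le(1+\delta)K_s+\delta\varepsilon\mathcal N$ in these sectors.

Write $\lambda\preceq\lambda'$ for $\lambda\le(1+C\delta)\lambda'+C\delta\varepsilon\mathcal N$. Replace the hard walls by the trap $V=E^{3/2}\,{\rm dist}(\cdot,\text{cell})$. This lowers the levels. Theorem 1 then applies, and its error in (3.7) is below $\delta\varepsilon$ if $\alpha$ is small.

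To restore hard walls in either system, cut off each coordinate between the distances $\ell$ and $2\ell$ from the cell. For states of energy at most $2E$, the loss of squared norm is at most $C/(E^{1/2}\ell)\ll\delta$. The IMS cost is $C\mathcal N/\ell^2$.

Indicating the side of the cell as an argument, we obtain in every neutral spin sector

$$\lambda_k^B(L+6\ell)\preceq\lambda_k^{K_s}(L+2\ell),\qquad\lambda_k^K(L+6\ell)\preceq\lambda_k^B(L+2\ell),\tag{4.5}$$

whenever $\mathcal N\le N_1$ and the right side is at most $E/2$.

### C. Assembly of the cells

The Bose gas also satisfies (2.4), by inequality (A5) with lower endpoint zero and the positivity of $U_\tau$ near the origin. Its high levels are therefore negligible in the same way.

Let $Z_B(L')$ be its partition function in a square of side $L'$. Gluing cells and localizing with independent labels give, respectively,

$$T\ln Z_B(L')\le(L'+C)^2p_B,\qquad L^2p_B(\mu)\le T\ln Z_B(L+2\ell;\,\mu+C\ell^{-2}).\tag{4.6}$$

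By (4.4), the terms with $N>L^2\varepsilon^{1-\nu}$ are negligible in the last trace. The others give $0\le p_B\lesssim\varepsilon^{2-\nu}$ for any fixed small $\nu$.

The function $p_B$ is jointly convex in $(T,\mu,h_e,h_h)$ and increasing in $T$. Changes of $O(\delta\varepsilon)$ in its arguments therefore change it by $\lesssim\delta\varepsilon^{2-\nu}$. Multiplying $K_B$ by $1+O(\delta)$ amounts to such a change and an overall factor $1+O(\delta)$.

Equations (4.3), (4.5) and (4.6) now give the upper bound on $p_\Lambda$ in (4.1), with $\gamma=\alpha/4$.

For the lower bound, fill $\Lambda$ with cells of side $L+6\ell$, separated by corridors of width $\ell$. In each cell, take the Gibbs mixture of the neutral fermion levels that (4.5) associates with the low boson levels. Use the product of these mixtures as a trial state.

It remains to bound the interaction between cells. Pair the electrons and holes in a cell with minimal total length $\mathcal L$. By (2.5),

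$$\langle\mathcal L\rangle\le N_1\rho+CL\langle\mathcal N_*\rangle\lesssim N_1+LE\lesssim N_1.$$

Two neutral cells at distance $R$ interact by at most $C(N_1+\mathcal L)(N_1+\mathcal L')/R^3$. The total per cell is thus $\lesssim N_1^2/\ell^3\ll\delta\varepsilon$. The variational principle and the second inequality in (4.6) complete the proof. All estimates are uniform as $T\to0$ and apply unchanged to fully polarized states. ∎

## V. LUMINESCENCE LINE SHIFT AND SPIN POLARIZATION

At $T=0$ and zero field, define the energy density above $-E_bn$ by

$$e(n)=\sup_\mu[\mu n-\limsup p_\Lambda].$$

Define $e_{\rm pol}(n)$ in the same way for the fully polarized gas.

Fournais *et al.* [20] proved that spinless bosons with a nonnegative, radial, compactly supported potential of scattering length $a$ have the energy density

$$e_a(n)=\frac{2\pi n^2Y}M\Big[1-Y|\ln Y|+\big(2\gamma_E+\tfrac12+\ln\pi\big)Y+o(Y)\Big],\qquad Y=\frac1{|\ln na^2|},\tag{5.1}$$

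where $\gamma_E$ is Euler's constant.

Since $e_a=o(n^2)$, we have $p_B(\mu=n)\ge2n^2$ at small $n$. By convexity, the suprema for both systems are attained in $0\le\mu\le n$. Theorem 2 with $\varepsilon=n$ gives

$$e(n)=e_B(n)+O(n^{2+\gamma}),\tag{5.2}$$

where $e_B$ is the ground-state energy density of (3.5). The same relation holds for the polarized gas. In particular, $e_{\rm pol}$ of the Coulomb system is given by (5.1) with $a=a_t$.

We may choose $U_s$ proportional to $U_t$, because the scattering length decreases continuously and strictly to zero as a potential is switched off. Then $e_B$ lies between the spinless energies for $U_s$ and $U_t$. By convexity, the blue shift, defined as the derivative of the energy with respect to the exciton number, is

$$\frac{de}{dn}=\frac{4\pi\hbar^2n}{M|\ln na_t^2|}\,[1+o(1)],\tag{5.3}$$

with $\hbar$ restored. This is Schick's law [15], obtained here from the electron-hole Hamiltonian.

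The ferromagnetic criterion also follows. If $a_s\ge a_t$, then $U_s\ge U_t$, and the polarized state minimizes (3.5).

If $a_s<a_t$, put every boson in the spin state $(|{\uparrow\uparrow}\rangle+|{\downarrow\downarrow}\rangle)/\sqrt2$. Then $\langle P^e\rangle=1/2$, so the effective potential is $\frac34U_t+\frac14U_s$. Its scattering length is strictly smaller than $a_t$. Equations (5.1) and (5.2) give

$$\begin{cases}0\le e_{\rm pol}-e\le Cn^{2+\gamma},&a_s\ge a_t,\\[2pt] c\,n^2Y^2\le e_{\rm pol}-e\le Cn^2Y^2,&a_s<a_t.\end{cases}\tag{5.4}$$

At low density, the sign of $\ln(a_t/a_s)$ thus replaces the sign of the mean-field parameter $V_{es}$ of [1].

## VI. DISCUSSION

The results confirm the operator structure proposed in [1] and the neglect of three-exciton terms. They replace its couplings and its linear blue shift.

They also answer the objection of [12] for the spectrum, dynamics and thermodynamics of a stable dilute gas. Exciton operators need not obey Bose commutation relations. It is enough that $J$ is nearly unitary between the low-energy subspaces. Two-exciton Pauli exchange is contained in $a_t$ and $a_s$, and all higher exchanges lie within the error bounds. Those bounds are smaller than the exchange scale $n^2Y^2$ by a power of $n$.

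For relaxation, take $E\sim Nn$, with $N$ at most a small power of $1/n$. The right side of (3.8) is then small on every time scale $|\ln n|^k/n$. On these scales, energy relaxation and bright-dark conversion may be calculated from (3.5). We have not derived a Boltzmann equation or the optical matrix elements.

There are three further limitations.

- Some stability condition is necessary, since $K_B\ge0$ cannot describe a bound complex. Structures with biexcitons, including ordinary single wells, are not covered.
- The required barrier width is not computed, and the exponents are far from optimal. We claim no numerical accuracy at experimental densities.
- The values of $a_t$ and $a_s$ for a given structure must come from a four-particle calculation.

## VII. CONCLUSION

We have derived a pair Hamiltonian for excitons with controlled errors. In any stable structure, it reproduces the low-energy levels and the dynamics of finitely many excitons. In sufficiently wide coupled wells, it reproduces the thermodynamics of the infinite degenerate gas to all orders in $1/|\ln n|$. The only interaction parameters needed are the two scattering lengths.

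## APPENDIX A: STABILITY OF WIDE COUPLED WELLS

Put $d=1/u(0)$. We measure lengths in units of $d$ and energies in units of $1/d$, so that the kinetic energy becomes $\mathcal T/d$. Here $o(1)$ refers to $d\to\infty$.

The function $y(1+r^2y^2)^{-1/2}$ is concave in $y>0$, so Jensen's inequality gives $u\le u_0=(1+r^2)^{-1/2}$. Also $u\to u_0$ uniformly, $u_{e,h}\ge(r^2+o(1))^{-1/2}$, and $1\ge E_b\to1$.

### 1. The kernel

Define

$$v(r)=\frac2{\sqrt\pi}\int_0^\infty\mathcal G(kr)\,m(k)\,dk,\qquad m(k)=\tfrac12\big(e^{-k^2}+\mathbf 1_{k<\sqrt\pi/2}\big).$$

First take $\mathcal G(x)=e^{-x^2}$. Then $v(0)=1$ and $v\le\min\{1,\frac12(u_0+1/r)\}$. The function $m-e^{-k^2}$ has zero integral and changes sign once, from plus to minus, so $v>u_0$ for $r>0$. The difference is asymptotic to $(\frac14-\frac\pi{24})r^2$ at zero and to $1/4r^3$ at infinity. For large $d$, therefore,

$$v-u\ge c\min(r^2,r^{-3}),\qquad u_{e,h}-v\ge c(1+r)^{-3}.\tag{A1}$$

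Now take $\mathcal G=\beta*\beta$, where $\beta$ is a smoothly truncated Gaussian, rescaled so that $\mathcal G(0)=1$ and $\int_0^\infty\mathcal G=\sqrt\pi/2$. For a distant truncation, the change of $v$ is an arbitrarily small multiple of $\min(r^2,r^{-3})$. At small $r$ this follows from closeness in $C^2$. At large $r$, the integral condition lets us replace $m$ by $m-1=O(k^2)$ in the change. Thus (A1) persists.

Fix this $\mathcal G$, and let $A$ be the radius of its support. Define $v_<$ and $v_>$ by restricting the integral to $k>A/s$ and $k<A/s$. The properties of these kernels stated in Lemma 1 follow directly.

### 2. Potential energy

We have the identity

$$K-Q_>=\mathcal T/d+Q_<+\sum_{\rm like}(u_{e,h}-v)+\sum_{\rm unlike}(v-u)-(1-E_b)\mathcal N/2,\tag{A2}$$

where

$$Q_<=\frac1{\sqrt\pi}\int_{A/s}^\infty dk\,k^2m(k)\int dz\,\Big|\sum_aq_a\beta\big(k(z_a-z)\big)\Big|^2.$$

This proves the second bound in (2.3). Each $(k,z)$ corresponds to a disc of diameter $A/k$, and any discs may be discarded in a lower bound.

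Call an electron-hole pair *good* if $D>\max(D_0,4r)$, where $D_0\ge8$ is a large constant. Good pairs are disjoint. Call the other particles *bad*.

For a good pair, keep the discs that contain one of its members and have diameter below $\min(s,D/2)$. They contain no other particle. They contribute $1-v(r)-\mathcal E(r)$, where the missing scales give

$$0\le\mathcal E\le Cr^2(D^{-3}+s^{-3}),\qquad\mathcal E\le C(D^{-1}+s^{-1})\min(r^2,1).$$

Choose $D_0$ and $s$ so large that $\mathcal E\le(1-u_0)/2$. Adding the pair's own terms from (A2) gives $E_b-u-\mathcal E$.

The nearest other particle forms a like pair, of size at most $5D/4$, with one member of the good pair. Each like pair is used at most twice, so $\sum_{\rm good}D^{-3}\le C\Xi$.

A bad particle with no neighbor within distance 1 receives a fixed positive energy from the discs of diameter below 1. Every other bad particle either belongs to a like pair of size at most $D_0+1$, or lies within distance 1 of an unlike member of such a pair. Each such member serves at most one particle that is not of the first kind. The number of these bad particles is therefore at most $C\Xi$.

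Since $1-E_b=o(1)$, we obtain for large $d$

$$K-Q_>\ge\mathcal T/d+c(\Xi+\mathcal N_{\rm bad})+\sum_{\rm good}\big[E_b-u-\mathcal E+2c_1D^{-3}\big],\tag{A3}$$

with $c$ and $c_1$ independent of $d$.

### 3. Internal motion

Split the kinetic energy density of each good pair into its relative and center-of-mass parts. At fixed $R$ and fixed other particles, with $D>D_0$, the pair is good exactly on the disc $r<D/4$. Consider on this disc the Neumann form

$$\mathfrak h=-\Delta_r/2d+E_b-u-\mathcal E+c_1D^{-3}+s^{-3}.$$

We claim that $\mathfrak h\ge0$ for large $d$, uniformly in $D$ and $s$.

Suppose that $\psi$ is a normalized eigenfunction with a negative eigenvalue. For any fixed $r_0>0$ and large $d$, the potential exceeds some $c(r_0)>0$ when $r\ge r_0$. Testing the equation against $(r-r_0)_+^2\psi$ gives

$$c(r_0)\,\|(r-r_0)_+\psi\|^2\le1/2d.$$

Hence $\langle r^2\rangle=o(1)$ uniformly, and $\langle\mathcal E\rangle=o(1)(D^{-3}+s^{-3})$.

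Next localize between $r=D/8$ and $r=D/4$. The form $-\Delta_r/2d+E_b-u$ is nonnegative on the inner piece by the definition of $E_b$. It is nonnegative on the outer piece because $u<E_b$ there. The IMS error is at most $C\langle r^2\rangle/(dD^4)$. The terms $c_1D^{-3}+s^{-3}$ dominate both errors, which is a contradiction.

With $C_0=1$ in the present units, we conclude that

$$K_s\ge c(\Xi+\mathcal N_{\rm bad})+\sum_{\rm good}\Big[\mathfrak h+\frac{|\nabla_R|^2}{2Md}+\frac{c_1}{D^3}\Big].\tag{A4}$$

Each summand is a nonnegative quadratic form on the set where the pair is good. This proves (2.3).

### 4. The remaining bounds

For $0\le D_1<D_2$ and any upper endpoint $D_3$,

$$\int_{D_1}^{D_3}\frac{|\psi|^2\,D\,dD}{(1+D)^{2+\nu}}\le C\int_{D_1}^{D_3}\big(|\psi'|^2+\mathbf 1_{D<D_2}|\psi|^2\big)D\,dD,\tag{A5}$$

with $C$ independent of $D_3$. For $D_3\le D_2$ this is trivial. Otherwise, the Cauchy-Schwarz inequality bounds $|\psi(D)|^2$, for $D\ge D_2$, by $C\ln(2+D)$ times the right side.

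For good pairs with $r\le1$, apply (A5) with $D_1=D_0$ and $D_2=2D_0$ along rays in the Voronoi cells of the other particles. By (A4), the sum of $D^{-2-\nu}$ over these pairs is at most $CK_s$.

The potential in $\mathfrak h$ is bounded below, and it is at least $c$ for $r\ge1$. Hence $\mathbf 1_{r>1}\le C\mathfrak h+C\mathbf 1_{r\le1}$, which extends the bound to all good pairs. Their members have $l_a\ge3D/4$, and the bad particles are controlled by (A4). This proves (2.4).

Finally, for $1\le r\le\rho$ put

$$\vartheta=\frac\pi2\,\frac{\sinh\kappa(r-1)}{\sinh\kappa(\rho-1)},$$

and extend it by constants. The IMS formula gives $\mathfrak h\ge c\sin^2\vartheta-C|\vartheta'|^2$. For small fixed $\kappa$, the right side is at least $c'\mathbf 1_{r>\rho}-Ce^{-2\kappa\rho}$. Good pairs with $D<20\rho$ number at most $C\rho^3\Xi$. Together with (A4), these bounds prove (2.5). ∎

## APPENDIX B: ZERO-ENERGY SOLUTION FOR TWO EXCITONS

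We work in one symmetry channel and write $(\phi\phi,F)$ for the integral over $r_1,r_2$.

### 1. Existence

Put $F_0=I[\theta\ln R]$. By (3.2), $K_4F_0\in L^2_{3/2}$. By (2.2), $K_4\ge c(1+\varrho)^{-3}$. The functions

$$\psi_\epsilon=-(K_4+\epsilon)^{-1}K_4F_0$$

are therefore bounded in $L^2_{-3/2}$ as $\epsilon\to0$. Adding a weak limit to $F_0$ gives a solution $F\in L^2_{-3/2}$ of $K_4F=0$.

Let $g=(\phi\phi,F)$ and $F_1=F-Ig$. Projecting the equation gives $\Delta g=M(W\phi\phi,F)$. Hence, by (3.2),

$$F\in L^2_{-\sigma}\quad\Longrightarrow\quad g\in L^2_{-\sigma},\quad\Delta g\in L^2_{3-\sigma}.\tag{B1}$$

### 2. Excited and ionized components

Equations (B1) and (3.2) give $K_4F_1\in L^2_{3/2}$. The projection

$$(\phi\phi,F_1)=\tau(\phi\phi,X[g\phi\phi])$$

belongs to every $L^2_\sigma$, because the product of the four functions $\phi$ decays exponentially in $\varrho$.

Lemma 2 with a fixed large $b$, combined with (2.2), gives

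$$c\|\psi\|^2\le\langle\psi,K_4\psi\rangle+C\|(\phi\phi,\psi)\|^2.\tag{B2}$$

Apply this to $\psi=mF_1$, where

$$m=(\varrho_0^2+\varrho^2)^{3/4}(1+\epsilon\varrho^2)^{-2},\qquad\epsilon\le\varrho_0^{-2}.$$

Since $|\nabla m|\le Cm/\varrho_0$, the errors from commuting $m$ with $K_4$ and with the projection are at most $C\varrho_0^{-2}\|mF_1\|^2$. For large $\varrho_0$ they are absorbed by the left side of (B2).

Letting $\epsilon\to0$ gives $F_1\in L^2_{3/2}$. The potentials are infinitesimally form bounded, so also $\nabla F_1\in L^2_{3/2}$.

### 3. The open channel

We use McOwen's theorem [21]. If $1<\sigma<2$ and $j\in L^2_\sigma(\mathbb R^2)$ has zero integral, then $\Delta g_1=j$ has a solution with $g_1\in L^2_{\sigma-2}$ and $\nabla g_1\in L^2_{\sigma-1}$.

Harmonic functions in $L^2_{-3/2}$ are constant. Taking $\sigma=3/2$, we obtain

$$g=\theta(A_1\ln R+A_2)+g_1,\qquad g_1\in L^2_{-1/2}.$$

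Thus $F\in L^2_{-7/6}$. Equation (B1) now allows $\sigma=11/6$, which gives the bounds on $g_1$ stated in Lemma 3.

It remains to show that $A_1\ne0$. Put

$$Z=I\theta,\qquad Z_\epsilon=I\big[\theta\,{\rm K}_0(\sqrt{M\epsilon}\,R)\big]/|\ln\sqrt\epsilon|,$$

where ${\rm K}_0$ is the modified Bessel function. By (3.2) and dominated convergence, $Z_\epsilon\to Z$ in $L^2_{-3/2}$ and $(K_4+\epsilon)Z_\epsilon\to K_4Z$ in $L^2_{3/2}$.

Testing the equation for $\psi_\epsilon$ against $Z_\epsilon$ and passing to the limit gives

$$\langle K_4Z,F\rangle=\langle K_4Z,F_0\rangle-\langle Z,K_4F_0\rangle=4\pi/M.$$

The last equality is Green's formula, with flux $2\pi/M$ in each of the two pairings. The same formula applied to $F$ gives $\langle K_4Z,F\rangle=4\pi A_1/M$. Hence $A_1=1$, and (3.3) holds with $a_\tau=e^{-A_2}$. ∎
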